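\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title[Global well-posedness of the cubic and subcubic NLS]
{On the global well-posedness of the cubic and subcubic NLS on $L^2(\R)+H^1(\T)$}
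\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A01, 35A02, 35Q55}
\keywords{Nonlinear Schr\"odinger equation, tooth problem, non-decaying data, global well-posedness, bilinear estimates}

\begin{document}

\begin{abstract}
We prove that the one-dimensional nonlinear Schr\"odinger equation with nonlinearity $\pm|u|^{\alpha-1}u$ is globally well-posed in $L^2(\R)+H^1(\T)$ for every $\alpha\in[1,3]$, for both signs and for data of any size. Chaichenets, Hundertmark, Kunstmann and Pattakos obtained this for $\alpha=2$. The result follows from global well-posedness in a larger space of non-decaying functions, which contains $L^2(\R)$, $H^{1/2}(\T)$ and all bounded H\"older functions of exponent greater than $1/2$. Complete integrability is not used.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns global solutions of the nonlinear Schr\"odinger equation (NLS)
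\begin{equation}\label{nls}
\iu u_t+\partial_x^2u\pm|u|^{\alpha-1}u=0\quad\text{on }\R\times\R,\qquad u|_{t=0}=u_0,
\end{equation}
with $u_0=v_0+w_0\in L^2(\R)+H^1(\T)$. Functions on $\T=\R/2\pi\mathbb Z$ are identified with periodic functions on $\R$. Both signs are allowed throughout. Such data describe a periodic signal that has been altered locally, and the corresponding Cauchy problem was named the \emph{tooth problem} in \cite{teeth}.

One looks for a solution $u=v+w$, where $w$ solves the periodic NLS with datum $w_0$. The local part then has to solve the modified NLS
\begin{equation}\label{mod}
\iu v_t+\partial_x^2v\pm G_\alpha(w,v)=0,\qquad v|_{t=0}=v_0,
\end{equation}
with $G_\alpha(w,v)=|v+w|^{\alpha-1}(v+w)-|w|^{\alpha-1}w$. The following is known from \cite{CHKP}; for the periodic problem with $\alpha\ge2$ see \cite{LRS}.

\begin{thm}\label{thm:known}
Let $\alpha\in[1,3]$. The periodic NLS is globally well-posed in $H^1(\T)$. For $w_0\in H^1(\T)$ and $v_0\in L^2(\R)$, problem \eqref{mod} has a unique solution
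\[
v\in C([0,T],L^2(\R))\cap L^{\frac{4(\alpha+1)}{\alpha-1}}([0,T],L^{\alpha+1}(\R)),
\]
where $T>0$ depends only on $\norm{v_0}_2$ and $\norm{w_0}_{H^1(\T)}$.
\end{thm}

The local theory of \cite{CHKP} extends to $\alpha\le5$. Its global theorem is for $\alpha=2$, where Gronwall's inequality controls $\norm{v}_2$. That argument adapts to $\alpha<2$. For $\alpha>2$ the derivative of $\norm v_2^2$ contains a term of size $\int|v|^\alpha$, and the argument breaks down.

The later global results that we know of require bounded initial data. Klaus and Kunstmann \cite{KK} treat the defocusing equation in $H^1(\R)+H^s(\T)$, with $s>3/2$ for $\alpha=3$ and $s>5/2$ for larger powers. Kotani, Wang, Xu and Zhang \cite{KWXZ} solve the cubic equation of either sign for data in $W^{5,\infty}(\R)$, and Klaus \cite{Klaus} solves the defocusing cubic equation in the modulation space $M^{\infty,1}(\R)$. These two papers rely on complete integrability. Athanassoulis \cite{Ath} treats the focusing powers $2\le\alpha\le3$ for bounded data with $\partial_xu_0\in L^2(\R)$, a condition which excludes non-constant periodic backgrounds. None of these results admits a general perturbation $v_0\in L^2(\R)$.

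Our first main result is the following.

\begin{thm}[Global well-posedness of the tooth problem]\label{thm:tooth}
Let $\alpha\in[1,3]$, $w_0\in H^1(\T)$ and $v_0\in L^2(\R)$. For either sign, the solution $v$ of Theorem \ref{thm:known} exists for all $t\in\R$, and for every $T>0$
\begin{equation}\label{vbound}
\sup_{|t|\le T}\norm{v(t)}_2\le C\norm{v_0}_2 .
\end{equation}
The constant depends on $T$ and is locally uniform in $(v_0,w_0)\in L^2(\R)\times H^1(\T)$. The map $(v_0,w_0)\mapsto v\in C([-T,T],L^2(\R))$ is continuous. Thus \eqref{nls} is globally well-posed in $L^2(\R)+H^1(\T)$.
\end{thm}

Periodicity of the background turns out to be irrelevant. To state this we need some notation. The letters $\kappa,\lambda$ denote numbers in $\{1,2,4,\dots\}$, and $I,J$ denote compact intervals of space and time. Fix a smooth even function $p$ with $1_{[-1,1]}\le p\le1_{[-2,2]}$, and let $P_{\le\kappa}$ be the Fourier multiplier with symbol $p(\xi/\kappa)$. Put $P_{>\kappa}=1-P_{\le\kappa}$, $P_1=P_{\le1}$, and $P_\kappa=P_{\le\kappa}-P_{\le\kappa/2}$ for $\kappa\ge2$. We write $g_\kappa=P_\kappa g$, and similarly $g_{\le\kappa}$ and $g_{>\kappa}$. Let
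\[
\norm g_{L^q_R}=\sup_{|I|=R}\norm g_{L^q(I)},\qquad
\norm g_{\cX}^2=\sum_\kappa\norm{g_\kappa}_{L^2_\kappa}^2,
\]
and let $\cX$ be the space of $g\in L^2_1$ with $\norm g_\cX<\infty$. So the mass at frequency $\kappa$ is measured over the distance that such waves travel in unit time. The solution space $\cY(J)$ consists of those $u\in C(J,\cX)$ for which
\[
Y_\kappa(u)=\sup_{t\in J}\norm{u_\kappa(t)}_{L^2_\kappa}
+\kappa^{1/2}\sup_{|I|=1}\norm{u_\kappa}_{L^2(J\times I)}
+\sup_{|I|=\kappa}\norm{u_{>\kappa}}_{L^4(J\times I)}
\]
is square summable in $\kappa$. Its norm is the $\ell^2$ norm of this sequence. Elements of $\cY(J)$ are locally in $L^4$, so \eqref{nls} makes sense for them in distributions.

\begin{thm}[Global well-posedness without decay]\label{thm:X}
Let $\alpha\in[1,3]$ and $J=[-T,T]$ with $T>0$ arbitrary. For either sign the following hold.
\begin{enumerate}
\item[(i)] For every $u_0\in\cX$, \eqref{nls} has exactly one solution $u\in\cY(J)$.
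\item[(ii)] The map $u_0\mapsto u$ is continuous from $\cX$ to $C(J,\cX)$.
\item[(iii)] If $u_0,\tilde u_0\in\cX$ and $u_0-\tilde u_0\in L^2(\R)$, then $u-\tilde u\in C(J,L^2(\R))$ and
\[
\norm{u-\tilde u}_{L^\infty(J,L^2(\R))}+\norm{u-\tilde u}_{L^4(J\times\R)}\le C\norm{u_0-\tilde u_0}_2,
\]
where $C$ depends on $T$ and is locally uniform in $(u_0,\tilde u_0)\in\cX\times\cX$.
\end{enumerate}
\end{thm}

\begin{rem}
The space $\cX$ contains $L^2(\R)$, and its $2\pi$-periodic elements form $H^{1/2}(\T)$. By uniqueness, periodic data have periodic solutions. Hence data in $L^2(\R)+H^{1/2}(\T)$ have global solutions which are continuous with values in that space.

Moreover, $\cX$ contains every $g$ with $\norm{g_\kappa}_{L^2_1}\lesssim\kappa^{-s}$ for some $s>1/2$. This covers bounded $s$-H\"older functions, finite sums of periodic $H^s$ functions with unrelated periods, $W^{5,\infty}(\R)$, and the data of \cite{Ath}. We do not study the persistence of higher regularity.
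\end{rem}

\begin{rem}
The H\"older exponent $1/2$ cannot be included for all $\alpha\in[1,3]$. The function $e^{-\iu x^2/4}(1+x^2)^{-1/4}$ is bounded and $1/2$-H\"older. For $\alpha=1$ its evolution at time $1$ has modulus comparable to $|x|^{-1/2}$ near $0$, so it is not locally in $L^2$. This is an instance of dispersive blow-up, cf.\ \cite{BS}.
\end{rem}

We do not settle the remaining mass-subcritical range $3<\alpha<5$. Remark \ref{rem:three} explains where $\alpha\le3$ is used.

Instead of estimating the mass of $v$, we estimate the energy of $u_{\le N}$ on intervals of length $N$, in the spirit of the $I$-method \cite{CKSTT}. For $u_0\in\cX$ this energy is initially $o(N^2)$. Two facts keep it small compared with $N^2$.

First, collecting mass $m$ in a unit interval out of a background of bounded density requires kinetic energy of order $m^3$. This controls the potential energy for $\alpha\le3$. The idea of controlling the focusing energy through mass transfer is due to Athanassoulis \cite{Ath}. We use a localized version, formulated with Lipschitz weights.

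Second, a wave of frequency $\kappa\gtrsim N^{2/3}$ crosses so much of the background that it sees a bounded average of $|u|^2$. We prove this by an interaction Morawetz identity, following Planchon and Vega \cite{PV} and the translation-invariant formulation of Ifrim and Tataru \cite{IT}. The use of frequency-dependent time scales is borrowed from \cite{KT,Dodson}, and that of frequency envelopes from Tao.

Section \ref{sec:pre} collects notation and linear estimates. Theorem \ref{thm:X} is proved in Section \ref{sec:X}, and Theorem \ref{thm:tooth} is deduced from it in Section \ref{sec:tooth}. The Appendix contains the proof of the bilinear estimate.

\section{Prerequisites}\label{sec:pre}

Put $\cL=\iu\partial_t+\partial_x^2$ and $f(z)=\mp|z|^{\alpha-1}z$, so that \eqref{nls} reads $\cL u=f(u)$. We write $\jb z=(1+|z|^2)^{1/2}$ and $g^h(x)=g(x-h)$. The \emph{spectrum} of a function is the support of its spatial Fourier transform. By $\tilde P_\kappa$ we denote a smooth multiplier at scale $\kappa$ whose symbol equals $1$ for $\kappa/4\le|\xi|\le4\kappa$ and is supported in $\kappa/8\le|\xi|\le8\kappa$.

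The operators
\[
P_{\le\kappa},\quad P_{>\kappa},\quad\tilde P_\kappa,\quad\kappa^{-1}\partial_xP_{\le\kappa},\quad\kappa\,\partial_x^{-1}P_{>\kappa}
\]
are convolutions with measures of uniformly bounded total variation. By Minkowski's inequality they are uniformly bounded in each of the translation-invariant norms below. We use this without comment, as well as Bernstein's inequality $\norm{g_\kappa}_{L^q_R}\lesssim\kappa^{1/2-1/q}\norm{g_\kappa}_{L^2_R}$ for $q\ge2$ and $R\ge1$.

Fix a Schwartz function $\chi\ge0$ with spectrum in $[-\frac14,\frac14]$, $\chi(0)=1$ and $\chi\ge\frac12$ on $[-1,1]$. For an interval $I$ with centre $x_I$ let
\[
\chi_I(x)=\chi\Big(\frac{x-x_I}{|I|}\Big),\qquad\varpi_I(x)=\Big\langle\frac{x-x_I}{|I|}\Big\rangle^{-2}.
\]
Then $|\chi_I^{(j)}|\lesssim|I|^{-j}\varpi_I$. The integral of a nonnegative function against $\varpi_I$ is bounded by a constant times the supremum of its integrals over the translates of $I$. For $|I|=1$ the spectra of the functions $\chi_Ig_\kappa$ have bounded overlap, whence
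\begin{equation}\label{embed}
\norm g_{L^2_1}\lesssim\norm g_\cX,\qquad
\norm{g_{>\lambda}}_{L^2_1}^2\lesssim\sum_{\kappa>\lambda}\norm{g_\kappa}_{L^2_\kappa}^2 .
\end{equation}

\begin{lem}[Size estimates]\label{lem:size}
Let $\alpha\in[1,3]$. For $a,b\in\mathbb C$,
\begin{equation}\label{size}
|Df(a)|\lesssim\jb a^2,\qquad|Df(a+b)-Df(a)|\lesssim1+|a||b|+|b|^2 .
\end{equation}
There is $\beta\in[2,3)$ such that for each $a$ some polynomial $p_a$ in $b,\bar b$ of degree at most $3$ satisfies
\begin{equation}\label{taylor}
|f(b)-p_a(b)|\lesssim|b-a|+|b-a|^\beta,\qquad|Df(b)-Dp_a(b)|\lesssim1+|b-a|^{\beta-1}.
\end{equation}
The constants depend only on $\alpha$.
\end{lem}

\begin{proof}
For $\alpha\in\{1,3\}$ take $p_a=f$ and $\beta=2$. For $1<\alpha\le2$, $Df$ is globally H\"older of exponent $\alpha-1$. Take the first Taylor polynomial at $a$ and $\beta=2$. For $2<\alpha<3$, $D^2f$ is globally H\"older of exponent $\alpha-2$. Take the second Taylor polynomial and $\beta=\alpha$. The same facts give \eqref{size}.
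\end{proof}

\begin{prop}[Strichartz and local smoothing estimates]\label{prop:str}
(See \cite{KeelTao,KPV}.) Call $(q,r)\in[2,\infty]^2$ admissible if $\frac2q+\frac1r=\frac12$. For admissible $(q,r)$, $(\tilde q,\tilde r)$ and $t_0\in J$,
\[
\norm z_{L^q(J,L^r)}\lesssim\norm{z(t_0)}_2+\norm{\cL z}_{L^{\tilde q'}(J,L^{\tilde r'})}.
\]
Moreover, $\norm{e^{\iu t\partial_x^2}\tilde P_\kappa g}_{L^\infty_xL^2_t}\lesssim\kappa^{-1/2}\norm{\tilde P_\kappa g}_2$.
\end{prop}

\begin{lem}[Christ--Kiselev]\label{lem:CK}
(See \cite{CK} and \cite[Lemma 2.4]{Tao}.) Let $B_1,B_2$ be Banach spaces and $q>2$. If $G\mapsto\int_JK(t,s)G(s)\dd s$ is bounded from $L^2(J,B_1)$ to $L^q(J,B_2)$, then so is the operator obtained by restricting the integral to $s<t$. Its norm is larger by at most a factor depending on $q$.
\end{lem}

For a function $z$ on $J\times\R$ put
\[
[z]^2=\norm z_{L^\infty(J,L^2)}^2+\sup_h\norm{z^h\,\cL z}_{L^1(J\times\R)} .
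\]

\begin{lem}[Bilinear estimate]\label{lem:bil}
There is an absolute constant $c=2^{-k}\le\frac18$ with the following property. Let $r>0$ and $a,z\in C(J,L^2)$ with $\cL a,\cL z\in L^1(J,L^2)$. Assume that $a$ has spectrum in $|\xi|\le4c\kappa$ and that $z$ has spectrum in $\kappa/8\le|\xi|\le8\kappa$. Put
\[
m=\sup_{t\in J}\norm{a(t)}_{L^2_r}^2,\qquad\Sigma=\norm{\Im(\bar a\,\cL a)}_{L^1(J\times\R)} .
\]
Then
\[
\sup_h\norm{a^hz}_{L^2(J\times\R)}^2\lesssim\Big(\frac{m+\Sigma}\kappa+\frac{m|J|}r\Big)[z]^2 .
\]
\end{lem}

Finally, recall that for $\alpha\in[1,3]$ and $u_0\in H^1(\R)$, \eqref{nls} has a global solution $u\in C(\R,H^1(\R))$; see \cite{Caz}.

\section{Proof of Theorem \ref{thm:X}}\label{sec:X}

We first bound $H^1(\R)$ solutions in $\cY$, independently of their total mass and energy. We then estimate differences of solutions and pass to the limit.

\subsection{The a priori bound}

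For $g\in\cX$ define the frequency envelope
\[
\gamma_\kappa(g)=\kappa^{-1/16}+\sum_\lambda\min\Big(\frac\kappa\lambda,\frac\lambda\kappa\Big)^{1/16}\norm{g_\lambda}_{L^2_\lambda}.
\]
By Young's inequality, $g\mapsto(\gamma_\kappa(g))_\kappa$ is Lipschitz from $\cX$ to $\ell^2$. Doubling $\kappa$ changes $\gamma_\kappa$ by a factor between $2^{-1/16}$ and $2^{1/16}$.

\begin{prop}[A priori bound]\label{prop:apriori}
For $D\ge1$ and $T>0$ there is $\delta>0$ with the following property. Let $u_0\in H^1(\R)$ with $\norm{u_0}_\cX\le D$, and let $N$ be a power of $8$ such that $\sum_{\kappa\ge N}\gamma_\kappa(u_0)^2\le\delta^2$. Then on $[-T,T]$ the solution satisfies
\[
Y_\kappa(u)\le C(\alpha,D,T,N)\,\gamma_\kappa(u_0)\qquad\text{for all }\kappa .
\]
\end{prop}

In this subsection implicit constants depend only on $\alpha$ and $D$. We use a small number $\eta>0$, to be fixed in terms of $\alpha$ and $D$, and a parameter $\eps$ with
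\begin{equation}\label{eps}
N^{-1/6}\le\eps\le\eta^6 .
\end{equation}
In particular $N$ is large when $\eta$ is small. Put
\[
\kappa_0=N^{2/3},\qquad\tau_\kappa=\min(1,\kappa/N)^4,\qquad R_\kappa=\max(\kappa,N),
\]
\[
\mu_\kappa=\frac N\kappa\quad(\kappa\le N),\qquad
\mu_\kappa=\max\Big\{\Big(\frac N\kappa\Big)^{1/16},\frac{\gamma_\kappa(u_0)}\delta\Big\}\quad(\kappa\ge N).
\]
For $\kappa\ge N$ we have $\mu_\kappa\le\mu_N=1$ and $2^{-1/16}\le\mu_{2\kappa}/\mu_\kappa\le2^{1/16}$. Also $\sum_{\kappa\ge N}\mu_\kappa^2\lesssim1$, and $\tau_\kappa^{1/4}\mu_\kappa\le1$ for all $\kappa$.

Write $\phi=u_{\le N}$ and $\psi=u_{>N}$. By \eqref{embed} we can fix $C_0$, depending only on $D$, with $\norm{\phi(0)}_{L^2_1}\le C_0$. Let $\cB$ be the set of $1$-Lipschitz functions $b\colon\R\to[0,\kappa_0]$ that are supported in some interval of length $3N$. We measure concentration of mass by
\[
W(t)=\sup_{b\in\cB}\big(\norm{b\phi(t)}_2-C_0\norm b_2\big)\ge0,
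\]
and set
\[
\cA(t)=\max\Big\{\frac{W(t)}N,\ \frac{\norm{\phi_x(t)}_{L^2_N}}N,\ \sup_{\kappa\ge N}\frac{\norm{u_\kappa(t)}_{L^2_\kappa}}{\mu_\kappa}\Big\}.
\]

Let $J=[t_0,t_1]$ with $|J|\le\eta^4$. A \emph{$\kappa$-box} is a set $J'\times I$ with $J'\subset J$, $|J'|\le\tau_\kappa$ and $|I|=R_\kappa$. Let $\norm G_{q,\kappa}$ be the supremum of the $L^q$ norms of $G$ over all $\kappa$-boxes, and let
\[
\norm G_{Z_\kappa}=\sup_h\norm{\jb{u^h}G}_{2,\kappa},\qquad
\norm F_{Z_\kappa^*}=\sup\big\{\norm{FG}_{1,\kappa}:\norm G_{Z_\kappa}\le1\big\}.
\]
These norms are invariant under spatial translations and change by a bounded factor when $\kappa$ is doubled. The norms $\norm\cdot_{q,\kappa}$ and $\norm\cdot_{Z_\kappa}$ are nondecreasing in $\kappa$. If $|g|\le\nu*\jb u$ for a positive measure $\nu$ of mass $O(1)$, as is the case for any frequency projection of $u$, then
\begin{equation}\label{Z}
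\norm{gG}_{2,\kappa}\lesssim\norm G_{Z_\kappa},\qquad\norm{gG}_{Z^*_\kappa}\lesssim\norm G_{2,\kappa}.
\end{equation}
Finally, define
\begin{align*}
\norm G_{X_\kappa}={}&\sup_{t\in J}\norm{G(t)}_{L^2_{R_\kappa}}\\
&+\max_{\min(\kappa,N)\le\lambda\le\kappa}\Big\{\Big(\frac\kappa\lambda\Big)^{\frac12}\norm G_{2,\lambda}
+\Big(\frac\kappa\lambda\Big)^{\frac18}\Big(\tau_\kappa^{-\frac18}\norm G_{4,\lambda}+\eta^{-1}\norm G_{Z_\lambda}\Big)\Big\}.
\end{align*}
Every $\lambda$ in this maximum has $\tau_\lambda=\tau_\kappa$. Our bootstrap hypothesis, assumed in Lemmas \ref{lem:cons}--\ref{lem:comm}, is
\begin{equation}\label{boot}
\mathcal N(J):=\max\Big\{\sup_{t\in J}\cA(t),\ \sup_{\kappa>\kappa_0}\frac{\norm{u_\kappa}_{X_\kappa}}{\mu_\kappa}\Big\}\le\eps .
\end{equation}

\begin{lem}[Consequences of the bootstrap hypothesis]\label{lem:cons}
For $t\in J$,
\begin{gather}
\norm{u(t)}_{L^2_r}^2\lesssim r\quad(r\ge\eta^4\kappa_0),\qquad1+\norm{\phi(t)}_\infty\lesssim\eta\kappa_0,\label{density}\\
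\norm{\phi(t)}_{L^4_N}^4\lesssim\big(W(t)+N^{1/2}\big)\eps N.\label{potential}
\end{gather}
Moreover,
\begin{gather}
\norm{u_\kappa}_{X_\kappa}+\tau_\kappa^{-1/8}\norm{u_{>\kappa}}_{4,\kappa}+\eta^{-1}\norm{u_{>\kappa}}_{Z_\kappa}\lesssim\eps\mu_\kappa\qquad(\kappa\ge1),\label{high}\\
\norm u_{Z_\kappa}\lesssim\kappa/\mu_\kappa\qquad(\kappa\ge\kappa_0).\label{full}
\end{gather}
\end{lem}

\begin{proof}
Let $r_0=(\eps N)^{2/3}$, so that $1\le r_0\le\eta^4\kappa_0$. For $|I|=r_0$, test $W(t)\le\eps N$ with $b=(r_0-\dist(\cdot,I))_+$. This gives $r_0\norm\phi_{L^2(I)}\lesssim r_0^{3/2}$. Also $\norm\psi_{L^2_1}\lesssim\eps$ by \eqref{embed}. The first bound in \eqref{density} follows by covering. The second follows from
\[
\norm\phi_\infty^2\lesssim\norm\phi_{L^2_1}^2+\norm\phi_{L^2_1}\norm{\phi_x}_{L^2_1}\lesssim r_0^2 .
\]

For \eqref{potential}, split an interval of length $N$ into unit intervals $I_j$ and let $m_j=\int_{I_j}|\phi|^2\lesssim\kappa_0$. For a small constant $\theta>0$ the function $b=\max_j(\theta m_j-\dist(\cdot,I_j))_+$ belongs to $\cB$. Hence
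\[
\theta^2\sum m_j^3\le\norm{b\phi}_2^2\le2W^2+2C_0^2\sum\theta^2m_j^2(1+2\theta m_j).
\]
Choose $\theta$ with $8C_0^2\theta\le1$ and use $\sum m_j^2\le N^{1/3}(\sum m_j^3)^{2/3}$. We obtain $\sum m_j^3\lesssim W^2+N$. Now sum the inequalities
\[
\int_{I_j}|\phi|^4\le m_j^{3/2}\big(m_j^{1/2}+2\norm{\phi_x}_{L^2(I_j)}\big)
\]
by Cauchy--Schwarz. Since $\sum m_j\lesssim N\le(\eps N)^2$, this proves \eqref{potential}.

We turn to \eqref{high}. For $\lambda>R_\kappa$, \eqref{boot} gives
\begin{equation}\label{tail}
\norm{u_\lambda}_{4,\kappa}+\eta^{-1}\norm{u_\lambda}_{Z_\kappa}\le(R_\kappa/\lambda)^{1/8}\eps\mu_\lambda\le(R_\kappa/\lambda)^{1/16}\eps\mu_{R_\kappa}.
\end{equation}
In particular $\norm\psi_{4,N}\lesssim\eps$. The bound for $\norm{u_\kappa}_{X_\kappa}$ needs proof only for $\kappa\le\kappa_0$. In that case $\norm{u_\kappa(t)}_{L^2_N}\lesssim\eps\mu_\kappa$, by the bound for $\phi_x$ if $\kappa\ge2$ and by \eqref{density} if $\kappa=1$. Since $\tau_\kappa\le\kappa_0^{-2}\le\kappa^{-2}$, Bernstein's inequality gives
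\[
\norm{u_\kappa}_{4,\kappa}\lesssim(\tau_\kappa\kappa)^{1/4}\eps\mu_\kappa\le\tau_\kappa^{1/8}\eps\mu_\kappa,
\]
and then
\[
\norm{u_\kappa}_{Z_\kappa}\lesssim\eta\kappa_0\tau_\kappa^{1/2}\eps\mu_\kappa+\norm\psi_{4,N}\norm{u_\kappa}_{4,\kappa}\lesssim\eta\eps\mu_\kappa .
\]
Thus $\norm{u_\kappa}_{X_\kappa}\lesssim\eps\mu_\kappa$ for all $\kappa$. Consequently, for $\kappa<\lambda\le N$ we have $\norm{u_\lambda}_{4,\kappa}\lesssim\eps(N/\lambda)^{1/2}$ and $\norm{u_\lambda}_{Z_\kappa}\lesssim\eta\eps N/\lambda$. Summing these bounds and \eqref{tail} over $\lambda$ proves \eqref{high}.

Finally, \eqref{potential} and $\norm\psi_{4,N}\lesssim1$ give, for $\kappa\ge\kappa_0$,
\[
\norm u_{Z_\kappa}\le\norm{\jb u}_{4,\kappa}^2\lesssim(R_\kappa/N)^{1/2}(\tau_\kappa^{1/2}N+1)\lesssim\kappa/\mu_\kappa.\qedhere
\]
\end{proof}

The truncated solution satisfies
\[
\cL u_{\le\kappa}=f(u_{\le\kappa})+\cR_\kappa,\qquad\cR_\kappa:=P_{\le\kappa}f(u)-f(u_{\le\kappa}).
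\]

\begin{lem}[Control of the nonlinearity]\label{lem:nonlin}
Let $\kappa\ge16$, $\ell=u_{\le\kappa/16}$ and $y=\ell_x/\kappa$. Then
\[
\norm y_{2,\kappa}+\norm{|y|^\beta}_{Z_\kappa^*}+\norm{P_{>\kappa}f(u)}_{Z^*_\kappa}+\norm{\cR_\kappa}_{Z_\kappa^*}\lesssim\eps\mu_\kappa .
\]
\end{lem}

\begin{proof}
For $\kappa\le N$ the first term is bounded by $C\kappa^{-1}\sup_t\norm{\phi_x}_{L^2_N}\lesssim\eps\mu_\kappa$. For $\kappa>N$, writing $u_{\le\kappa}=\phi+\sum_{N<\lambda\le\kappa}u_\lambda$ bounds it by
\[
C\eps\sum_{N\le\lambda\le\kappa}(\lambda/\kappa)^{1/2}\mu_\lambda\lesssim\eps\mu_\kappa .
\]

For the second term, H\"older's inequality, \eqref{high} and $\eps\mu_\lambda\le\tau_\lambda^{-1/4}$ give
\[
\norm{|u_\lambda|^{\beta-1}}_{2,\lambda}\le\norm{u_\lambda}_{2,\lambda}^{3-\beta}\norm{u_\lambda}_{4,\lambda}^{2\beta-4}
\lesssim(\eps\mu_\lambda)^{\beta-1}\tau_\lambda^{\frac{4-\beta}4}\le\eps\mu_\lambda\tau_\lambda^{\frac{3-\beta}2}.
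\]
For $\lambda\le\kappa$, a $\kappa$-box is covered by $\tau_\kappa R_\kappa/(\tau_\lambda R_\lambda)$ $\lambda$-boxes. So \eqref{Z} yields
\[
\Big(\frac\lambda\kappa\Big)^\beta\norm{|u_\lambda|^\beta}_{Z_\kappa^*}\lesssim\eps\mu_\kappa\tau_\kappa^{\frac{3-\beta}2}\,\frac{\sigma_\lambda}{\sigma_\kappa},
\qquad\sigma_\lambda:=\lambda^\beta\mu_\lambda\tau_\lambda^{\frac{2-\beta}2}R_\lambda^{-\frac12}.
\]
The ratio $\sigma_{2\lambda}/\sigma_\lambda$ equals $2^{3-\beta}>1$ for $\lambda<N$ and is at least $2$ for $\lambda\ge N$. Since $G\mapsto\norm{|G|^\beta}_{Z_\kappa^*}^{1/\beta}$ is a translation-invariant norm, we conclude that
\[
\norm{|y|^\beta}_{Z_\kappa^*}^{1/\beta}\lesssim\sum_{\lambda\le\kappa}\frac\lambda\kappa\norm{|u_\lambda|^\beta}_{Z_\kappa^*}^{1/\beta}\lesssim(\eps\mu_\kappa)^{1/\beta}.
\]

For every $a\in\mathbb C$, the function $p_a(\ell)$ has spectrum in $|\xi|\le3\kappa/8$ and is annihilated by $P_{>\kappa}$. At a given point $x$ we use this with $a=\ell(x)$. If $k_\kappa$ is the kernel of $P_{\le\kappa}$, then \eqref{taylor} gives
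\[
|P_{>\kappa}f(\ell)|\lesssim\int|k_\kappa(h)|\big(|\ell^h-\ell|+|\ell^h-\ell|^\beta\big)\dd h .
\]
By Jensen's inequality,
\begin{equation}\label{jensen}
|\ell^h-\ell|^s\le|\kappa h|^s\int_0^1|y^{\theta h}|^s\dd\theta\qquad(s\ge1).
\end{equation}
The first two bounds of the lemma therefore give $\norm{P_{>\kappa}f(\ell)}_{Z_\kappa^*}\lesssim\eps\mu_\kappa$. Next, $u_{\le\kappa}-\ell=P_{\le\kappa}u_{>\kappa/16}$, so \eqref{size}, \eqref{Z} and \eqref{high} imply
\[
\norm{f(u)-f(\ell)}_{Z_\kappa^*}+\norm{f(u_{\le\kappa})-f(\ell)}_{Z_\kappa^*}\lesssim\norm{u_{>\kappa/16}}_{Z_\kappa}\lesssim\eps\mu_\kappa .
\]
This bounds $P_{>\kappa}f(u)$, and also $\cR_\kappa=f(u)-f(u_{\le\kappa})-P_{>\kappa}f(u)$.
\end{proof}

\begin{lem}[High frequencies]\label{lem:lin}
Let $\kappa>\kappa_0$ and $J'=[t',t'']\subset J$ with $|J'|\le\tau_\kappa$. Then
\[
\norm{1_{J'}u_\kappa}_{X_\kappa}\lesssim\norm{u_\kappa(t')}_{L^2_{R_\kappa}}+\eta\eps\mu_\kappa .
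\]
\end{lem}

\begin{proof}
All functions are considered on $J'$ and extended by zero. We first show that every $z$ as in Lemma \ref{lem:bil} satisfies
\begin{equation}\label{star}
\norm z_{X_\kappa}\lesssim[z]+\norm z_{L^6(J'\times\R)} .
\end{equation}
Let $\min(\kappa,N)\le\lambda\le\kappa$ and $|I|=R_\lambda$. We apply Lemma \ref{lem:bil} with $r=\eta^4\kappa$ to $a=\chi_I$ and to $a=\chi_Iu_{\le c\lambda}$. In both cases $m\lesssim\min(r,R_\lambda)$ by \eqref{density}, and $|J'|/r\le1/\kappa$. In the first case $\Sigma=0$. In the second case, since $\bar\zeta f(\zeta)$ is real for all $\zeta\in\mathbb C$,
\[
\Im(\bar a\,\cL a)=\chi_I^2\Im(\overline{u_{\le c\lambda}}\,\cR_{c\lambda})+2\chi_I\chi_I'\Im(\overline{u_{\le c\lambda}}\,\partial_xu_{\le c\lambda}).
\]
By \eqref{density}, \eqref{full} and Lemma \ref{lem:nonlin},
\[
\Sigma\lesssim\norm u_{Z_\lambda}\norm{\cR_{c\lambda}}_{Z_\lambda^*}+\lambda|J'|\lesssim\eta^4\lambda .
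\]
Either $\lambda=\kappa$ or $R_\lambda=\lambda$. Hence Lemma \ref{lem:bil} gives
\begin{equation}\label{LS}
\sup_h\norm{\jb{u_{\le c\lambda}^h}z}_{2,\lambda}\lesssim\min(\eta^4,\lambda/\kappa)^{1/2}[z]\le\eta(\lambda/\kappa)^{1/4}[z].
\end{equation}
Trivially $\norm z_{2,\lambda}\le\tau_\kappa^{1/2}[z]$, and one of the numbers $\tau_\kappa$, $\lambda/\kappa$ equals $1$. So $\norm z_{2,\lambda}\lesssim(\tau_\kappa\lambda/\kappa)^{1/2}[z]$, and
\[
\norm z_{4,\lambda}\le\norm z_{2,\lambda}^{1/4}\norm z_{L^6}^{3/4}\lesssim(\tau_\kappa\lambda/\kappa)^{1/8}\big([z]+\norm z_{L^6}\big).
\]
By \eqref{high}, $\norm{u_{>c\lambda}}_{4,\lambda}\lesssim\eps\tau_\kappa^{-1/8}$. Therefore
\[
\sup_h\norm{u_{>c\lambda}^hz}_{2,\lambda}\lesssim\eps(\lambda/\kappa)^{1/8}\big([z]+\norm z_{L^6}\big).
\]
Together with \eqref{LS} this proves \eqref{star}.

Now let $|I|=R_\kappa$ and $z=\chi_Iu_\kappa$. Then $\cL z=F_1+F_2$, where
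\[
F_1=2\chi_I'\partial_xu_\kappa+\chi_I''u_\kappa,\qquad F_2=\chi_IP_\kappa f(u).
\]
We have $\norm{F_1}_{L^1L^2}\lesssim\eta^4\eps\mu_\kappa$ by \eqref{boot}. By Lemma \ref{lem:nonlin} and $\norm\zeta_{Z_\kappa}\le\eta\norm\zeta_{X_\kappa}$, every function $\zeta$ satisfies
\begin{equation}\label{pair}
\sup_h\norm{\zeta^h\cL z}_{L^1(J'\times\R)}\lesssim\eta\eps\mu_\kappa\big(\norm\zeta_{L^\infty L^2}+\norm\zeta_{X_\kappa}\big).
\end{equation}
Let $G$ be a test function of norm at most $1$ in $L^1L^2$ or in $L^{6/5}$, and solve $\cL\zeta=\tilde P_\kappa G$, $\zeta(t'')=0$. Proposition \ref{prop:str} gives $[\zeta]+\norm\zeta_{L^6}\lesssim1$, so $\norm\zeta_{X_\kappa}\lesssim1$ by \eqref{star}. Since $\tilde P_\kappa z=z$, integration by parts and \eqref{pair} yield
\[
\Big|\iint z\bar G\Big|\le\norm{z(t')}_2\norm{\zeta(t')}_2+\norm{\zeta\,\cL z}_{L^1}\lesssim M:=\norm{u_\kappa(t')}_{L^2_{R_\kappa}}+\eta\eps\mu_\kappa .
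\]
By duality, $\norm z_{L^\infty L^2}+\norm z_{L^6}\lesssim M$. Using \eqref{star}, and \eqref{pair} with $\zeta=z$, we get $\norm z_{X_\kappa}^2\lesssim M^2+M\norm z_{X_\kappa}$. This norm is finite because $u\in C(J,H^1)$, so $\norm z_{X_\kappa}\lesssim M$. As $\chi_I\ge\frac12$ on $I$ and $I$ is arbitrary, the lemma follows.
\end{proof}

The next lemma controls the errors in the local conservation laws for $\phi$.

\begin{lem}[Almost conservation]\label{lem:comm}
Let $\Xi$ be one of $\chi_I\phi_{xx}$, $\chi_If(\phi)$ and $b^2\phi$, where $|I|=N$ and $b\in\cB$. Then
\[
Q(\Xi):=\int_J\Big|\int\bar\Xi\,\cR_N\dd x\Big|\dd t\lesssim\eta\eps^2N^2 .
\]
Moreover,
\begin{equation}\label{phiZ}
\norm{|\phi|+|\phi_x|}_{Z_N}\lesssim\eta\eps\kappa_0N .
\end{equation}
\end{lem}

\begin{proof}
We have $\jb u\lesssim\eta\kappa_0+|\psi|$ and $\norm{|\phi|+|\phi_x|}_{2,N}\lesssim\eps N$. By \eqref{Z} and \eqref{high},
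\[
\norm{\psi^h(|\phi|+|\phi_x|)}_{2,N}\lesssim N\norm\psi_{Z_N}\lesssim\eta\eps N .
\]
This proves \eqref{phiZ}.

Let $\ell$ and $y$ be as in Lemma \ref{lem:nonlin} with $\kappa=N$. Put $g=|u-\ell|+|\phi-\ell|$ and $\omega=(|\ell|+g)g$. Then $\norm\omega_{2,N}\lesssim\eta\eps$ by \eqref{Z} and \eqref{high}. We claim that every $\Lambda\in C(J,L^2)$ with spectrum in $|\xi|\le N/4$ satisfies
\begin{equation}\label{low}
Q(\Lambda)\lesssim\sup_{h,h'}\int_J\int|\Lambda^h||\psi|\big(1+|y^{h'}|^{\beta-1}+\omega\big)\dd x\dd t .
\end{equation}
Indeed, $\int\bar\Lambda\cR_N=\int\bar\Lambda(f(u)-f(\phi))$, and by \eqref{size}
\[
f(u)-f(\phi)=\partial_zf(\ell)\psi+\partial_{\bar z}f(\ell)\bar\psi+O\big((1+\omega)|\psi|\big).
\]
Since $P_{\le N/2}\psi=0$, we have $\int\bar\Lambda\,\partial_zf(\ell)\psi=\int\psi\,P_{>N/2}(\bar\Lambda\,\partial_zf(\ell))$. The function $\bar\Lambda\,\partial_zp_a(\ell)$ has spectrum in $|\xi|\le N/2$. Subtracting it with $a=\ell(x)$ and using \eqref{taylor}, we find
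\[
|P_{>N/2}(\bar\Lambda\,\partial_zf(\ell))|\lesssim|\Lambda|+\int|k_{N/2}(h)||\Lambda^h|\big(1+|\ell^h-\ell|^{\beta-1}\big)\dd h .
\]
The term with $\bar\psi$ is treated in the same way. Now \eqref{jensen} gives \eqref{low}.

Consider $\Xi=\chi_I\phi_{xx}$. By \eqref{high} and Lemma \ref{lem:nonlin},
\[
Q(\chi_I(\phi-\ell)_{xx})\lesssim N^2\norm{u_{>N/16}}_{Z_N}\norm{\cR_N}_{Z_N^*}\lesssim\eta\eps^2N^2 .
\]
To $\Lambda=\chi_I\ell_{xx}$ we apply \eqref{low}. Here $\ell_{xx}=N^2k*y$ with $\norm k_1\lesssim1$, and $|y^h||y^{h'}|^{\beta-1}\le|y^h|^\beta+|y^{h'}|^\beta$. Hence, by \eqref{Z},
\[
Q(\chi_I\ell_{xx})\lesssim N^2\norm\psi_{Z_N}\big(\norm y_{2,N}+\norm{|y|^\beta}_{Z_N^*}+\norm\omega_{2,N}\big)\lesssim\eta\eps^2N^2 .
\]

For the other two choices of $\Xi$, \eqref{density} shows that, for a suitable $I$ of length $N$,
\[
|\Xi|\lesssim\kappa_0^2\varpi_I|\phi|,\qquad|\Xi_x|\lesssim\kappa_0^2\varpi_I(|\phi|+|\phi_x|).
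\]
We have $\Xi_{>N/8}=N^{-1}k*\Xi_x$ with $\norm k_1\lesssim1$. Since $\kappa_0^3=N^2$, \eqref{phiZ} gives
\[
Q(\Xi_{>N/8})\lesssim N^{-1}\kappa_0^2\cdot\eta\eps\kappa_0N\cdot\eps=\eta\eps^2N^2 .
\]
Finally, $\norm y_\infty\lesssim\kappa_0$, $\norm y_{2,N}\lesssim\eps$ and $N^{1/2}\le\eps\kappa_0$. So the bracket in \eqref{low} is $O(\eps\kappa_0)$ in the norm $\norm\cdot_{2,N}$, and
\[
Q(\Xi_{\le N/8})\lesssim\kappa_0^2\norm\psi_{Z_N}\,\eps\kappa_0\lesssim\eta\eps^2N^2.\qedhere
\]
\end{proof}

\begin{lem}[One time step]\label{lem:step}
Let $\eta$ be sufficiently small, depending only on $\alpha$ and $D$, and let $\eps$ satisfy \eqref{eps}. If $\cA(t_0)\le\eta\eps$, then $\mathcal N([t_0,t_0+\eta^4])\le\eps$.
\end{lem}

\begin{proof}
We show that \eqref{boot} improves to $\mathcal N(J)\lesssim\eta^{1/4}\eps$.

For $b\in\cB$ we have
\[
\frac{\mathrm d}{\mathrm dt}\norm{b\phi}_2^2=4\int bb'\Im(\bar\phi\phi_x)\dd x+2\Im\int b^2\bar\phi\,\cR_N\dd x .
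\]
The first term is $O(\eps N\norm{b\phi}_2)$. By Lemma \ref{lem:comm}, $S=\sup_J\norm{b\phi}_2$ satisfies
\[
S^2\le\norm{b\phi(t_0)}_2^2+C\eta^4\eps NS+C\eta\eps^2N^2 .
\]
Thus $S\le\norm{b\phi(t_0)}_2+C\eta^{1/2}\eps N$, and so $W(t)\lesssim\eta^{1/2}\eps N$ on $J$. By \eqref{potential}, \eqref{density} and \eqref{eps}, for $|I|=N$,
\begin{equation}\label{pot2}
\int\chi_I|\phi|^{\alpha+1}\dd x\le\int\chi_I(|\phi|^2+|\phi|^4)\dd x\lesssim\eta^{1/2}\eps^2N^2 .
\end{equation}

Next put $H=-\phi_{xx}+f(\phi)$, so that $\iu\phi_t=H+\cR_N$. Then
\[
\frac{\mathrm d}{\mathrm dt}\int\chi_I\Big(\frac{|\phi_x|^2}2\mp\frac{|\phi|^{\alpha+1}}{\alpha+1}\Big)\dd x
=\Im\int\chi_I\bar H\cR_N\dd x-\Im\int\chi_I'\bar\phi_x(H+\cR_N)\dd x .
\]
By Lemma \ref{lem:comm}, the time integral of the first term is $O(\eta\eps^2N^2)$. For the second term, note that $\norm H_{L^2_N}\lesssim\eps N^2+\kappa_0^2N^{1/2}\lesssim\eps N^2$. By \eqref{phiZ}, its time integral is bounded by a constant times
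\[
N^{-1}\big(\eta^4\cdot\eps N\cdot\eps N^2+\eta\eps\kappa_0N\cdot\eps\big)\lesssim\eta\eps^2N^2 .
\]
Together with \eqref{pot2} this gives $\norm{\phi_x(t)}_{L^2_N}\lesssim\eta^{1/4}\eps N$ on $J$.

In particular $\norm{u_\kappa(t)}_{L^2_N}\lesssim\eta^{1/4}\eps\mu_\kappa$ for $\kappa_0<\kappa<N$ and all $t\in J$. For these $\kappa$, Lemma \ref{lem:lin} applied to every $J'$ gives $\norm{u_\kappa}_{X_\kappa}\lesssim\eta^{1/4}\eps\mu_\kappa$. For $\kappa\ge N$ we take $J'=J$ and get $\norm{u_\kappa}_{X_\kappa}\lesssim\eta\eps\mu_\kappa$. Altogether $\mathcal N(J)\le C\eta^{1/4}\eps\le\eps/2$.

It remains to justify the continuity argument. Since $u\in C(\R,H^1)$, we have $\norm{u_\kappa}_{X_\kappa}=O(\kappa^{-1/2})=o(\mu_\kappa)$ as $\kappa\to\infty$, uniformly in $t_1\in[t_0,t_0+\eta^4]$, with constants that may depend on $u$, $N$ and $\eta$. Each individual term of $\mathcal N([t_0,t_1])$ is continuous in $t_1$. Hence $\mathcal N([t_0,t_1])$ is continuous in $t_1$. At $t_1=t_0$ it is at most $C\cA(t_0)<\eps$.
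\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Every $b\in\cB$ varies by at most $1$ on a unit interval. Hence $\norm{b\phi(0)}_2\le C_0(\norm b_2+(3N)^{1/2})$, and $W(0)\lesssim N^{1/2}$. Also
\[
\norm{\phi_x(0)}_{L^2_N}\lesssim N\sum_{\kappa\le N}(\kappa/N)^{1/2}\norm{P_\kappa u_0}_{L^2_\kappa}\le N\gamma_N(u_0).
\]
Since $N^{-1/16}\le\gamma_N(u_0)\le\delta$, we get $\cA(0)\le C_1\delta$ for some $C_1\ge1$ depending only on $D$.

Let $n=\lceil T\eta^{-4}\rceil$ and $\delta=\eta^{n+6}/C_1$. The numbers $\eps_k=C_1\delta\eta^{-k}$, $1\le k\le n$, satisfy \eqref{eps}. By induction, Lemma \ref{lem:step} gives \eqref{boot} with $\eps=\eps_k$ on $[(k-1)\eta^4,k\eta^4]$. Now \eqref{high} and a covering argument show that $Y_\kappa(u)\le C\mu_\kappa\le C'\gamma_\kappa(u_0)$ on $[0,T]$, with $C,C'$ depending on $\alpha,D,T,N$. For negative times consider $\bar u(-t)$.
\end{proof}

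\subsection{Differences of solutions}

In this subsection $u,\tilde u\in\cY(J)$ are arbitrary solutions on a compact interval $J$, and $t_0\in J$. Implicit constants depend only on $\alpha$, $|J|$ and a bound for the norms of $u$ and $\tilde u$ in $\cY(J)$.

\begin{lem}[Free waves weighted by a solution]\label{lem:weight}
For $g\in L^2(\R)$,
\[
\norm{u\,e^{\iu t\partial_x^2}g}_{L^{9/4}(J,L^2)}\lesssim\norm g_2 .
\]
\end{lem}

\begin{proof}
We may assume that $g$ has compact spectrum. Let $\zeta=e^{\iu t\partial_x^2}g$. With the convention $u_{>c\kappa}=u$ for $c\kappa<1$,
\begin{equation}\label{para}
u\zeta=\sum_\kappa u_{>c\kappa}\zeta_\kappa+\sum_\lambda S_\lambda,\qquad S_\lambda=u_\lambda\sum_{\kappa\ge\lambda/c}\zeta_\kappa .
\end{equation}
For each $\kappa$, partition $\R$ into intervals $I$ of length $\kappa$ and put
\[
n_{\kappa,I}=\norm{\chi_I\zeta_\kappa(t_0)}_2+\norm{\cL(\chi_I\zeta_\kappa)}_{L^2(J\times\R)} .
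\]
As $\cL(\chi_I\zeta_\kappa)=2\chi_I'\partial_x\zeta_\kappa+\chi_I''\zeta_\kappa$, we have $\sum_In_{\kappa,I}^2\lesssim\norm{g_\kappa}_2^2$. Proposition \ref{prop:str} gives
\[
[\chi_I\zeta_\kappa]+\norm{\chi_I\zeta_\kappa}_{L^8L^4}\lesssim n_{\kappa,I}.
\]
By the inequalities of Minkowski and H\"older,
\[
\norm{u_{>c\kappa}\zeta_\kappa}_{L^{8/3}L^2}\lesssim\sup_{|I|=\kappa}\norm{u_{>c\kappa}}_{L^4(J\times I)}\norm{g_\kappa}_2 .
\]
The suprema are square summable in $\kappa$. So Cauchy--Schwarz bounds the first sum in \eqref{para}.

For $\lambda\le c\kappa$ apply Lemma \ref{lem:bil} with $a=\chi_Iu_\lambda$, $z=\chi_I\zeta_\kappa$ and $r=\kappa$. Here $m\lesssim\kappa/\lambda$. On $J\times I'$ with $|I'|=\kappa$, the $L^4$ norm of $u_\lambda$ is $O((\kappa/\lambda)^{1/4})$ and the $L^{4/3}$ norm of $P_\lambda f(u)$ is $O(\kappa^{3/4})$. Hence
\[
\Sigma\le\norm{\chi_I^2u_\lambda P_\lambda f(u)}_{L^1}+2\norm{\chi_I\chi_I'u_\lambda\partial_xu_\lambda}_{L^1}\lesssim\kappa\lambda^{-1/4}.
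\]
It follows that $\norm{u_\lambda\zeta_\kappa}_{L^2(J\times I)}\lesssim\lambda^{-1/8}n_{\kappa,I}$. For fixed $\lambda$, the spectra of the products $u_\lambda\zeta_\kappa$ have bounded overlap. Summing squares over $I$ and $\kappa$ therefore gives $\norm{S_\lambda}_{L^2L^2}\lesssim\lambda^{-1/8}\norm g_2$. Bernstein's inequality gives $\norm{S_\lambda}_{L^\infty L^2}\lesssim\lambda^{1/2}\norm g_2$. By H\"older's inequality in time,
\[
\norm{S_\lambda}_{L^{9/4}L^2}\lesssim\lambda^{-1/18}\norm g_2,
\]
which is summable in $\lambda$.
\end{proof}

\begin{prop}[Stability]\label{prop:stab}
Let $d=u-\tilde u$ and $U=\jb u+\jb{\tilde u}$. For every interval $I$ of length $R\ge1$,
\begin{equation}\label{stab}
\norm{\chi_Id}_{L^\infty(J,L^2)}+\norm{U\chi_Id}_{L^2(J\times\R)}\lesssim\norm{\chi_Id(t_0)}_2+\Omega(R),
\end{equation}
where
\[
\Omega(R)^2=\sum_\kappa\min(1,\kappa/R)^{1/2}\rho_\kappa^2,\qquad\rho_\kappa=Y_\kappa(u)+Y_\kappa(\tilde u).
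\]
If $d(t_0)\in L^2(\R)$, then $d\in C(J,L^2)$ and
\begin{equation}\label{stab2}
\norm d_{L^\infty(J,L^2)}+\norm d_{L^4(J\times\R)}\lesssim\norm{d(t_0)}_2 .
\end{equation}
\end{prop}

\begin{proof}
We have
\[
\cL(\chi_Id)=UG+\sum_\kappa F_\kappa,\qquad F_\kappa=2\chi_I'\partial_xd_\kappa+\chi_I''d_\kappa,
\]
where $|G|\lesssim U|\chi_Id|$ by \eqref{size}. Note that $U\chi_Id\in L^2(J\times\R)$, because $U$ is uniformly locally in $L^4$. For $J'\subset J$ let
\[
\norm z_{S(J')}=\norm z_{L^\infty(J',L^2)}+\norm z_{L^4(J'\times\R)}+\norm{Uz}_{L^{9/4}(J',L^2)} .
\]
By Proposition \ref{prop:str} and Lemma \ref{lem:weight}, the free evolution maps $L^2$ boundedly to $S(J')$. We estimate the Duhamel integrals of the forcing terms in this norm.

By Lemma \ref{lem:weight}, H\"older's inequality in time and duality,
\begin{equation}\label{dual}
\Big\|\int_{J'}e^{-\iu s\partial_x^2}(UG)(s)\dd s\Big\|_2\lesssim|J'|^{1/18}\norm G_{L^2(J'\times\R)}
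\end{equation}
for every $G\in L^2$. All time exponents in $S(J')$ exceed $2$. So Lemma \ref{lem:CK} bounds the Duhamel integral of $UG$ by the right-hand side of \eqref{dual}. (To work with bounded kernels, replace $U$ by $\min(U,n)$ and let $n\to\infty$.)

For $\kappa\le R$ we have $\norm{F_\kappa}_{L^1L^2}\lesssim(\kappa/R)^{1/2}\rho_\kappa$. These terms contribute $O(\Omega(R))$.

For $\kappa>R$ we have $F_\kappa=\tilde P_\kappa F_\kappa$. By the second term in the definition of $Y_\kappa$, we can write
\[
F_\kappa=(\kappa/R)^{1/2}\tilde P_\kappa(\varpi_I^{1/2}G_\kappa),\qquad\norm{G_\kappa}_{L^2(J\times\R)}\lesssim\rho_\kappa .
\]
The local smoothing estimate gives
\[
\sum_{\kappa>R}\frac\kappa R\norm{\varpi_I^{1/2}e^{\iu t\partial_x^2}\tilde P_\kappa g}_{L^2(J\times\R)}^2\lesssim\norm g_2^2 .
\]
By duality and Lemma \ref{lem:CK} with $B_1=\ell^2L^2$, these terms also contribute $O(\Omega(R))$.

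Altogether, if $t'$ is an endpoint of $J'$,
\[
\norm{\chi_Id}_{S(J')}\lesssim\norm{\chi_Id(t')}_2+|J'|^{1/18}\norm{U\chi_Id}_{L^2(J'\times\R)}+\Omega(R).
\]
For short $J'$ the middle term is absorbed. Iterating over a partition of $J$ gives $\norm{\chi_Id}_{S(J)}\lesssim\norm{\chi_Id(t_0)}_2+\Omega(R)$, and hence \eqref{stab}.

Now centre $I$ at $0$ and let $R\to\infty$. Then $\chi_I\to1$ and $\Omega(R)\to0$. Fatou's lemma gives $\norm d_{S(J)}\lesssim\norm{d(t_0)}_2$, which contains \eqref{stab2}. Thus $\cL d=UG$ with $G\in L^2(J\times\R)$. Continuity in $L^2$ follows from Duhamel's formula and \eqref{dual}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:X}]
Uniqueness follows from \eqref{stab2}.

Let $u_0\in\cX$. For dyadic $n$, let $u^{(n)}$ be the global $H^1$ solution with the Schwartz datum $u_0^{(n)}=\chi(\cdot/n)P_{\le n}u_0$. Only the pieces $P_\lambda u_0$ with $\kappa/8\le\lambda\le8\kappa$ contribute to $P_\kappa u_0^{(n)}$. Hence $\norm{u_0^{(n)}}_\cX\lesssim\norm{u_0}_\cX$ and $\gamma_\kappa(u_0^{(n)})\lesssim\gamma_\kappa(u_0)$, with absolute constants. So Proposition \ref{prop:apriori} applies with the same $D$ and $N$ for all $n$, and gives $Y_\kappa(u^{(n)})\le C\gamma_\kappa(u_0)$.

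The data $u_0^{(n)}$ are bounded in $L^2_1$ and converge to $u_0$ in $L^2_{\mathrm{loc}}$. Apply \eqref{stab} to $u^{(n)}-u^{(n')}$, let $n,n'\to\infty$, and then let $R\to\infty$. Since $\Omega(R)\to0$ uniformly in $n$ and $n'$, the sequence $u^{(n)}$ converges in $C(J,L^2_{\mathrm{loc}})$ to some $u$. It is bounded in $L^4_{\mathrm{loc}}$, so it also converges in $L^3_{\mathrm{loc}}$, and $u$ solves \eqref{nls}. By Fatou's lemma,
\begin{equation}\label{envelope}
Y_\kappa(u)\le C\gamma_\kappa(u_0).
\end{equation}
The equation gives $\norm{u_\kappa(t)-u_\kappa(s)}_\infty\le C_\kappa|t-s|^{1/4}$, because $f(u)$ is uniformly locally in $L^{4/3}$. Together with \eqref{envelope} this shows that $u\in C(J,\cX)$, and (i) is proved.

Since $\gamma\colon\cX\to\ell^2$ is continuous, $D$ and $N$ can be chosen uniformly on a neighbourhood of any given datum. So the constant in \eqref{envelope} is locally uniform, and (iii) follows from Proposition \ref{prop:stab}.

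For (ii), consider data converging to $u_0$ in $\cX$, with solutions $\tilde u^{(n)}$. By \eqref{envelope}, the sequences $(Y_\kappa(\tilde u^{(n)}))_\kappa$ are bounded in $\ell^2$ and have uniformly small tails. Apply \eqref{stab} to $u-\tilde u^{(n)}$, take the supremum over all $I$ of length $R$, let $n\to\infty$, and then let $R\to\infty$. We obtain $\sup_{t\in J}\norm{u(t)-\tilde u^{(n)}(t)}_{L^2_1}\to0$. Hence each dyadic piece converges in $C(J,L^2_\kappa)$. The uniform bound for the tails gives convergence in $C(J,\cX)$.
\end{proof}

\section{Proof of Theorem \ref{thm:tooth}}\label{sec:tooth}

Let $J=[-T,T]$, and let $w\in C(J,H^1(\T))$ be the periodic solution. We have $\norm{w_\kappa}_{L^2(\T)}\lesssim\kappa^{-1}$ and $\norm{w_{>\kappa}}_{L^4(\T)}\lesssim\kappa^{-3/4}$. Hence $Y_\kappa(w)\lesssim\kappa^{-1/2}$, and $w$ is the solution of Theorem \ref{thm:X} with datum $w_0$.

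Both $L^2(\R)$ and $H^1(\T)$ embed continuously into $\cX$. Let $u\in\cY(J)$ be the solution with datum $v_0+w_0$, and put $v=u-w$. By Theorem \ref{thm:X}(iii), $v$ belongs to $C(J,L^2)\cap L^4(J\times\R)$, solves \eqref{mod}, and satisfies \eqref{vbound}. As $w$ is bounded,
\[
|G_\alpha(w,v)|\lesssim|v|+|v|^3,\qquad\text{so}\qquad G_\alpha(w,v)\in L^1(J,L^2)+L^{8/7}(J,L^{4/3}).
\]
By Proposition \ref{prop:str}, $v\in L^q(J,L^r)$ for all admissible $(q,r)$. Therefore $v$ lies in the uniqueness class of Theorem \ref{thm:known} and extends the local solution to $J$. Since $T$ is arbitrary, that solution is global.

Finally, let $(v_0^{(n)},w_0^{(n)})\to(v_0,w_0)$. Then $w^{(n)}\to w$ uniformly on $J\times\R$, and $v^{(n)}$ is bounded in $L^4(J\times\R)$ by Theorem \ref{thm:X}(iii). By dominated convergence, $G_\alpha(w^{(n)},v)\to G_\alpha(w,v)$ in $L^1L^2+L^{8/7}L^{4/3}$. Moreover,
\[
|G_\alpha(w^{(n)},v^{(n)})-G_\alpha(w^{(n)},v)|\lesssim\big(1+|v|^2+|v^{(n)}|^2\big)|v^{(n)}-v| .
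\]
On $J'\subset J$ with $|J'|\le1$, the norm of the right-hand side in the same sum space is at most $C|J'|^{1/4}\norm{v^{(n)}-v}_{L^\infty L^2\cap L^8L^4}$. Applying Proposition \ref{prop:str} on finitely many short intervals gives $v^{(n)}\to v$ in $C(J,L^2)$. \qed

\begin{rem}\label{rem:three}
The restriction $\alpha\le3$ enters through Lemma \ref{lem:size} and through \eqref{pot2}. By \eqref{size}, the linearized nonlinearity is dominated by $1+|u|^2$, whose averages are controlled by the local conservation of mass. By \eqref{pot2}, the potential energy is dominated by the cost $m^3$ of collecting mass $m$.

In the focusing case a soliton of mass $m$ has negative energy of order $m^{(\alpha+3)/(5-\alpha)}$. For large $m$ this exceeds $m^3$ exactly when $\alpha>3$, so $\alpha=3$ is the limit of the present method. For the focusing sign and $\alpha=5$, global existence fails already when $w_0=0$; see \cite{Caz}. We do not know whether Theorem \ref{thm:tooth} holds for $3<\alpha<5$, or for the defocusing equation with $\alpha=5$.
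\end{rem}

\appendix
\section{The bilinear estimate}

\begin{proof}[Proof of Lemma \ref{lem:bil}]
The functions $a$ and $z$ have bounded spectrum. They are therefore absolutely continuous in time with values in every $H^k(\R)$, which justifies the computations below. Put $F=\cL z$ and
\[
B=\sup_h\norm{a^hz_x}_{L^2(J\times\R)}<\infty .
\]
We can write $z=k_1*z_x$ and $a_x=k_2*a$, where $\norm{k_1}_1\lesssim\kappa^{-1}$ and $\norm{k_2}_1\lesssim c\kappa$ with constants independent of $c$. Hence
\begin{equation}\label{absorb}
\sup_h\norm{a^hz}_{L^2}\lesssim B/\kappa,\qquad\sup_h\norm{a_x^hz}_{L^2}\lesssim cB .
\end{equation}
Since $F$ has spectrum in $|\xi|\le8\kappa$, the same reasoning gives
\begin{equation}\label{force}
\norm{z_xF}_{L^1}+\norm{zF_x}_{L^1}\lesssim\kappa[z]^2 .
\end{equation}

Let $q(x)=1_{x>0}\,e^{-x/r}$ and $\Theta=q*|a|^2$. We use $q'=\delta_0-q/r$, the bound $\norm{q*g}_\infty\lesssim\norm g_{L^1_r}$, and
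\[
\partial_t|a|^2=-2\partial_x\Im(\bar aa_x)+2\Im(\bar a\,\cL a).
\]
They give $0\le\Theta\lesssim m$ and
\begin{align*}
\Theta_x&=|a|^2+O(m/r),\\
\Theta_{xx}&=2\Re(\bar aa_x)+O(\kappa m/r),\\
\Theta_t&=-2\Im(\bar aa_x)+O\big(\kappa m/r+\norm{\Im(\bar a\,\cL a)(t)}_1\big).
\end{align*}
The local momentum identity for $z$ is
\[
\partial_t\Im(\bar zz_x)=\partial_x\big(\partial_x\Re(\bar zz_x)-2|z_x|^2\big)+\Re(\bar Fz_x-\bar zF_x).
\]
Consequently,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\Theta\Im(\bar zz_x)\dd x
=\int\Big(&2\Theta_x|z_x|^2+\Theta_{xx}\Re(\bar zz_x)\\
&+\Theta_t\Im(\bar zz_x)+\Theta\Re(\bar Fz_x-\bar zF_x)\Big)\dd x .
\end{align*}
Integrate over $J$, and use \eqref{force} and $\norm{z_x}_{L^\infty L^2}\lesssim\kappa[z]$. This yields
\[
\norm{az_x}_{L^2}^2\lesssim\norm{az_x}_{L^2}\norm{a_xz}_{L^2}+\kappa^2\Big(\frac{m+\Sigma}\kappa+\frac{m|J|}r\Big)[z]^2 .
\]
The same inequality holds for every translate of $a$. By \eqref{absorb}, the first term on the right is $O(cB^2)$. We take the supremum over translates and absorb this term by choosing $c$ small. The first bound in \eqref{absorb} completes the proof.
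\end{proof}

\end{document}
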